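# Conditional asymptotic stability of good Boussinesq solitons for all powers and all speeds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every energy-space solution of the generalized good Boussinesq equation that stays close to a soliton converges locally to a soliton. This holds for every power $p>1$ and every speed, whether stable, critical or unstable, and needs no symmetry. The first component converges uniformly on almost the whole sound cone. All such solutions scatter to a soliton plus a free wave in the energy norm if and only if $p\ge5$. For every unstable noncritical speed, the corresponding initial data form a Lipschitz manifold of codimension one.

## 1. Introduction

Consider
$$u_t=v_x,\qquad v_t=(-u_{xx}+u-f(u))_x,\qquad x\in\mathbb R,\tag{1}$$
where $p>1$ and $f(s)=|s|^{p-1}s$ or $f(s)=|s|^p$. Write $U=(u,v)$, $X^s=H^s\times H^{s-1}$, $X=X^1$ and $F(s)=\int_0^sf$.

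The equation is locally well posed in $X$, with continuous dependence and an existence time depending only on the norm [BCDM, Theorem 1.1]. It conserves
$$E(U)=\tfrac12\|U\|_X^2-\int F(u),\qquad P(U)=\int uv .$$
For $|c|<1$ it has the solitons $\mathbf Q_c(x-ct)$. Here $\mathbf Q_c=(Q_c,-cQ_c)$, and $Q_c$ is the positive even $H^1$ solution of $-Q''+(1-c^2)Q=Q^p$. By scaling,
$$\pi(c):=P(\mathbf Q_c)=-c(1-c^2)^{\frac{5-p}{2(p-1)}}\|Q_0\|_{L^2}^2,\qquad \operatorname{sgn}\pi'(c)=\operatorname{sgn}\big(c^2-\tfrac{p-1}4\big).\tag{2}$$

Call a solution $U\in C([0,\infty);X)$ **$\delta$-trapped at speed $c_0$** if
$$\sup_{t\ge0}\ \inf_{a\in\mathbb R}\|U(t)-\mathbf Q_{c_0}(\cdot-a)\|_X\le\delta .$$
If $c_0^2>\frac{p-1}4$, data at a small distance $\varrho$ from $\mathbf Q_{c_0}$ give $C\varrho$-trapped solutions ([BS]; see [BCDM, Theorem 1.3]). For $f(s)=|s|^{p-1}s$, the soliton is known to be orbitally unstable when $c_0^2\le\frac{p-1}4$ [L, LOWX].

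### Previous results

- Maulén [M] treated $c_0=0$, $p\ge2$, with $u$ even and $v$ odd. He proved that trapped solutions satisfy $u(t)\to Q_0$ uniformly on compact intervals. He also constructed the manifold of trapped even–odd data.
- Maulén and Muñoz [MM] proved local asymptotic stability for $2\le p<5$ and sufficiently large stable speeds. They list the unstable moving solitons and the critical speed as open problems.
- Bae, Cuccagna, Del Santo and Maeda [BCDM] covered the whole stable range $1<p<5$, $c_0^2>\frac{p-1}4$. They obtained integrated local energy decay, local $L^2$ convergence of $u$, and convergence of the speed.
- Li, Wang and Zhang [LWZ] classified even–odd solutions with energy at most slightly above $E(\mathbf Q_0)$, for $p$ above a number slightly less than $7$. For trapped solutions they use the local convergence of [M].

### New results

**Theorem 1.** *Let $p>1$ and $|c_0|<1$. There are $\delta_0,C_0>0$ with the following property. If $U$ is $\delta$-trapped at speed $c_0$ with $\delta\le\delta_0$, there are $C^1$ functions $c,\rho$ and a number $c_+$ such that $\mathbf r(t)=U(t)-\mathbf Q_{c(t)}(\cdot-\rho(t))$ satisfies $\|\mathbf r(t)\|_X+|c(t)-c_0|\le C_0\delta$, and the following hold for every $0<\sigma<1-C_0\delta^{p-1}$.*

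*(a) As $t\to\infty$, $c(t)\to c_+$ and $\dot\rho(t)\to c_+$. Moreover $U(t,\cdot+\rho(t))\to\mathbf Q_{c_+}$ weakly in $X$ and strongly in $X^s_{\rm loc}$ for all $s<1$.*

*(b) For every Lipschitz curve $x(t)$ with $|\dot x|\le\sigma$,*
$$\int_0^\infty\|\mathbf r(t)\|^2_{X(|x-x(t)|\le1)}\,dt+\int_1^\infty\|\mathbf r(t)\|^2_{X(|x|\le\sigma t)}\frac{dt}t\le C_\sigma\delta^2 .$$

*(c) $\|u(t)-Q_{c_+}(\cdot-\rho(t))\|_{L^\infty(|x|\le\sigma t)}\to0$ as $t\to\infty$.*

**Theorem 2.** *(a) If $p\ge5$ and $\delta_0$ is small enough, then in Theorem 1 there is $U_\infty\in X$ such that*
$$\|U(t)-\mathbf Q_{c_+}(\cdot-\rho(t))-S(t)U_\infty\|_X\to0,\tag{3}$$
*where $S(t)$ is the flow of (1) with $f=0$. In particular $\|U(t)-\mathbf Q_{c_+}(\cdot-\rho(t))\|_{X(|x|\le t)}\to0$.*

*(b) If $1<p<5$, then for every $|c_0|<1$ and $0<\delta\le\delta_0$, (3) fails for some $\delta$-trapped solution.*

**Theorem 3.** *Let $p>1$, $|c_0|<1$ and $c_0^2<\frac{p-1}4$. There is a splitting $X=X_{cs}\oplus\mathbb RY_+$, with $X_{cs}$ closed, such that the following holds. For every small $\delta>0$ there are $\varrho_0>0$ and a Lipschitz function*
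$$\Gamma:\{R\in X_{cs}:\|R\|_X<\varrho_0\}\to\mathbb R,\qquad|\Gamma(R)|\le C\|R\|_X^{\min(p,2)} .$$
*For $R$ in this ball and $|b|<\varrho_0$, the solution with datum $\mathbf Q_{c_0}+R+bY_+$ is $\delta$-trapped at speed $c_0$ if and only if $b=\Gamma(R)$. In that case it is $C\|R\|_X$-trapped.*

Theorem 1 removes all three restrictions of [M]: parity, zero speed and $p\ge2$. For even–odd solutions near $\mathbf Q_0$ one has $c\equiv\rho\equiv0$, and the conclusion of [M] follows. Theorem 1 also contains the asymptotic stability theorems of [MM, BCDM] and extends them to the critical and unstable speeds. Together with Theorem 3, it solves the problem on unstable moving solitons posed in [MM].

To my knowledge, the estimates on cones are new even for stable speeds, and Theorem 2 is new even for even–odd data. For $p<5$ we do not prove local convergence in the full norm of $X$ along all times. We also do not describe the set of trapped data at the critical speed.

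### Method

We combine two virial estimates, following the scheme of [KMM] that is also used in [M, MM]. The first is the momentum virial of [MPP]. The second is written in the dual variables of [M, MM], which also appear in the spectral analysis of [BCDM].

The main point is that the dual virial equals a square plus the quadratic form of the generalized KdV equation. For the weight $-Q'/Q$ of Martel [Ma] and Martel–Merle [MaMe], that form is itself a square. The same weight cancels the term linear in $\dot c$. We may therefore use orthogonality conditions that are nondegenerate at every speed, and $\pi'(c)$ plays no role in the decay estimate.

## 2. Modulation

Constants may depend on $p$ and $c_0$, and $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing. Put $\alpha=\min(1,p-1)$ and $\sigma_0=(1+|c_0|)/2$. For $c$ in a small compact neighbourhood of $c_0$, write
$$\omega=1-c^2,\quad Q=Q_c,\quad\Lambda=\partial_cQ_c,\quad V=pQ^{p-1},\quad L=-\partial_y^2+\omega-V .$$
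Then
$$LQ'=0,\qquad L\Lambda=2cQ.\tag{4}$$
Fix $\kappa\in(0,1]$ so that $Q^\alpha$, $Q$, $V$, and all derivatives of $Q$ and $V$ in $(y,c)$, are $O(e^{-4\kappa|y|})$.

Let $U$ be $\delta$-trapped. We decompose
$$U(t,y+\rho(t))=\mathbf Q_{c(t)}(y)+R(t,y),\qquad R=(\varepsilon,\eta),\qquad z=\eta+c\varepsilon,$$
subject to
$$\langle\varepsilon,Q'\rangle=\langle z,Q\rangle=0.\tag{5}$$
These conditions read $\langle u(\cdot+\rho),Q_c'\rangle=\langle(v+cu)(\cdot+\rho),Q_c\rangle=0$. At the soliton, their Jacobian in $(\rho,c)$ is $\operatorname{diag}(\|Q'\|_{L^2}^2,\|Q\|_{L^2}^2)$. The implicit function theorem therefore gives $c,\rho$ with $\|R\|_X+|c-c_0|\lesssim\delta$. They are $C^1$ because $U\in C^1([0,\infty);X^{-1})$.

Set $a=\dot\rho-c$ and
$$N=f(Q+\varepsilon)-f(Q)-V\varepsilon,\qquad G=f(Q+\varepsilon)-f(Q)-f(\varepsilon).$$
Since $f'$ is locally $\alpha$-Hölder,
$$|N|\lesssim|\varepsilon|^{1+\alpha},\qquad|G|\lesssim Q^\alpha|\varepsilon|.\tag{6}$$
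Equation (1) becomes
$$\begin{aligned}\varepsilon_t&=z'+a(Q+\varepsilon)'-\dot c\Lambda,\\ z_t&=(L\varepsilon+2cz-N)'+az'+\dot c\,(Q+\varepsilon).\end{aligned}\tag{7}$$
In the original frame, $\mathbf r=(r_1,r_2)=R(t,x-\rho)$ satisfies
$$\mathbf r_t=\mathcal A\mathbf r-(0,f(r_1)_x)+\mathbf g(t,x-\rho),\qquad\mathbf g=a\mathbf Q'-\dot c\,\partial_c\mathbf Q-(0,G'),\tag{8}$$
where $\mathcal A$ is the generator of $S(t)$.

For $A\ge A_0:=1/\kappa$ define $\theta_A(y)=\operatorname{sech}(y/A)$ and
$$\|R\|_A^2=\int\theta_A(\varepsilon'^2+\varepsilon^2+\eta^2),\qquad\|R\|_{\rm loc}=\|R\|_{A_0},$$
$$[R]^2=\int e^{-2\kappa|y|}\varepsilon^2+\langle z,Q'\rangle^2+\langle z,Q''\rangle^2 .$$
Thus $[R]\lesssim\|R\|_{\rm loc}\le\|R\|_A$. Differentiating (5) gives
$$a\big(\|Q'\|_{L^2}^2+\langle\varepsilon',Q'\rangle\big)+\dot c\,\langle\varepsilon,\Lambda'\rangle=\langle z,Q''\rangle,$$
$$\dot c\,\big(\|Q\|_{L^2}^2+\langle\varepsilon,Q\rangle+\langle z,\Lambda\rangle\big)-a\langle z,Q'\rangle=\langle2cz-N,Q'\rangle .$$
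Hence
$$|a|+|\dot c|\lesssim[R]\lesssim\delta.\tag{9}$$
In particular $\sup|\dot\rho|<\sigma_0$ for small $\delta$.

## 3. Integrated local energy decay

### The first virial

**Lemma 4.** *Let $x(t)$ be Lipschitz with $|\dot x|\le\sigma<1$, and assume $A^{-2}+2\|\varepsilon\|_{L^\infty}^{p-1}\le(1-\sigma)/2$. Let $\phi$ be a primitive of $\theta_A$, and put*
$$I_1=\int\phi(x-x(t))\,r_1r_2\,dx,\qquad m(t)=\sup_ye^{-\kappa|y|}(|\phi|+\theta_A)(y+\rho(t)-x(t)).$$
*Then, with $C$ independent of $A$ and of the curve,*
$$\dot I_1\le-\frac{1-\sigma}4\|\mathbf r(t,\cdot+x(t))\|_A^2+Cm(t)[R]\,\|R\|_{\rm loc}.$$

*Proof.* Evaluate all weights at $x-x(t)$, and $\mathbf g=(g_1,g_2)$ at $x-\rho$. Equation (8) gives
$$\begin{aligned}\dot I_1={}&-\frac12\int\theta_A\big(3r_{1,x}^2+r_1^2+r_2^2+2\dot x\,r_1r_2\big)+\frac12\int\theta_A''r_1^2\\&+\int\theta_A\big(r_1f(r_1)-F(r_1)\big)+\int\phi\,(g_1r_2+g_2r_1).\end{aligned}\tag{10}$$
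This is justified by mollification in $x$, since (8) is a constant-coefficient system whose forcing is continuous in $X$.

We have $\theta_A''\le A^{-2}\theta_A$ and $|sf(s)-F(s)|\le|s|^{p+1}$. So the first three integrals give the stated negative term. In the last integral, integrate $G'$ by parts and use (6) and (9). ∎

### The second virial

Let
$$\mu=-Q'/Q=\sqrt\omega\tanh\big(\tfrac{p-1}2\sqrt\omega\,y\big).$$
Then
$$\mu'=\frac{p-1}{p(p+1)}V>0,\qquad\omega=\mu^2+\frac{2\mu'}{p-1},\qquad\mu''=-(p-1)\mu\mu'.$$
Substitution gives
$$\omega\mu'-\mu'''-(\mu V)'=3\mu'(p\mu^2-\mu')=3\big(\mu'\mu^2-(\mu\mu')'\big).$$
For a smooth weight $\varphi$ with bounded derivatives of all orders $\ge 0$, and $\zeta\in H^3$, integration by parts gives
$$-\int\varphi\,\zeta L\zeta'=\frac32\int\varphi'\zeta'^2+\frac12\int\big(\omega\varphi'-\varphi'''-(\varphi V)'\big)\zeta^2 .$$
From now on $\varphi=\theta_A\mu$. Since $|\theta_A^{(j)}|\lesssim A^{-1}\theta_A$ for $j\ge1$, the last two identities yield
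$$-\int\varphi\,\zeta L\zeta'=\frac32\int\theta_A\mu'(\zeta'+\mu\zeta)^2+O(A^{-1})\int\theta_A(\zeta'^2+\zeta^2).\tag{11}$$

For $0<h\le1$, let $K$ be convolution with $k_h=h^{-1}k(\cdot/h)$, where $0\le k\in C_c^\infty(-1,1)$ has integral one. The weights $\theta_A$ and $\mu'$ change by a bounded factor over unit distances. In particular, uniformly in $A$,
$$\|\theta_A^{1/2}\partial_y^jK\zeta\|_{L^2}\le C_jh^{-j}\|\theta_A^{1/2}\zeta\|_{L^2}.\tag{12}$$
Define $\varepsilon_h=K\varepsilon$, $z_h=Kz$, $w_h=L\varepsilon_h+2cz_h$, and
$$I_2=\int\varphi\,z_h(L\varepsilon_h+cz_h),\qquad\mathcal D=\int\theta_A\mu'\big(w_h^2+3(z_h'+\mu z_h)^2\big).$$

**Lemma 5.** *With $C$ independent of $h,A,\delta$, and $C_h$ independent of $A,\delta$,*
$$\dot I_2\le-\tfrac14\mathcal D+\big(Ch+C_h(A^{-1}+\delta^\alpha)\big)\|R\|_A^2 .$$

*Proof.* Let $\partial_cI_2$ denote the derivative in $c$ with $\varepsilon_h,z_h$ held fixed. Then
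$$\dot I_2=\int\varphi\,w_h\,\partial_tz_h+\int\varphi\,z_hL\partial_t\varepsilon_h+\dot c\,\partial_cI_2 .$$
Applying $K$ to (7), we obtain
$$\dot I_2=-\frac12\int\varphi'w_h^2+\int\varphi\,z_hLz_h'+T_1+T_2+T_3,$$
where
$$\begin{aligned}T_1&=\int\varphi\,w_h\big(V\varepsilon_h-K(V\varepsilon)\big)',\\ T_2&=a\int\varphi\,z_hLKQ'+\dot c\int\varphi\,(w_hKQ-z_hLK\Lambda),\\ T_3&=\int\varphi\,w_h\big(-(KN)'+az_h'+\dot c\,\varepsilon_h\big)+a\int\varphi\,z_hL\varepsilon_h'+\dot c\,\partial_cI_2 .\end{aligned}$$
By (11) and (12), the first two terms equal $-\frac12\mathcal D+O(C_hA^{-1})\|R\|_A^2$. By (6), (9), (12) and the boundedness of $\mu$ and $\partial_c\mu$, we have $|T_3|\le C_h\delta^\alpha\|R\|_A^2$.

For $T_1$, write
$$\big(V\varepsilon_h-K(V\varepsilon)\big)'(y)=\int k_h(y-s)\big[(V'(y)-V'(s))\varepsilon(s)+(V(y)-V(s))\varepsilon'(s)\big]ds .$$
Since $|V'|+|V''|\lesssim\mu'$, this is bounded by $Ch\mu'K(|\varepsilon|+|\varepsilon'|)$. Thus
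$$|T_1|\le Ch\,\mathcal D^{1/2}\|R\|_A\le\tfrac14\mathcal D+Ch\|R\|_A^2 .$$

For $T_2$, note that $(K-1)Q$, $(K-1)\Lambda$ and their derivatives are $O(he^{-4\kappa|y|})$. Replace $KQ',KQ,K\Lambda$ by $Q',Q,\Lambda$. After moving $L$ off $\varepsilon_h$ and using (9), we see that this costs $O(h)\|R\|_{\rm loc}^2$. By (4) and $\mu Q=-Q'$, what remains is
$$\dot c\int\varphi\,Q\,(w_h-2cz_h)=-\dot c\,\langle\theta_AQ',L\varepsilon_h\rangle=\dot c\,\big\langle L\big((1-\theta_A)Q'\big),\varepsilon_h\big\rangle .$$
This is $O(A^{-1})\|R\|_{\rm loc}^2$, because $|1-\theta_A|\le|y|/A$ and $|\theta_A'|+|\theta_A''|\lesssim A^{-1}$. ∎

**Lemma 6.** *For every $\beta>0$ there are $C_\beta,h_\beta>0$ such that*
$$[R]^2\le\beta\|R\|_{\rm loc}^2+C_\beta\mathcal D$$
*for all $h\le h_\beta$, $A\ge A_0$, $c$ in the fixed neighbourhood of $c_0$, and $R\in X$ satisfying (5).*

*Proof.* Since $\mathcal D$ increases with $A$, take $A=A_0$. If the claim fails, there are $h_n\to0$, $c_n\to c$ and $R_n$ satisfying (5), with
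$$[R_n]=1,\qquad\|R_n\|_{\rm loc}^2\le1/\beta,\qquad\mathcal D_n\to0 .$$
Pass to a weak limit $R$ in the Hilbert space with norm $\|\cdot\|_{\rm loc}$. Conditions (5) pass to the limit. Rellich's theorem and $e^{-2\kappa|y|}=o(\theta_{A_0})$ give $[R]=1$.

Since $\mu'>0$, we have in distributions
$$z'+\mu z=0,\qquad L\varepsilon+2cz=0 .$$
The first equation says that $z$ is a multiple of $Q$, so $z=0$ by (5). Hence $L\varepsilon=0$. The Wronskian $\varepsilon Q''-\varepsilon'Q'$ is constant and integrable, so it vanishes. Thus $\varepsilon$ is a multiple of $Q'$, and $\varepsilon=0$ by (5). This contradicts $[R]=1$. ∎

**Proposition 7.** *For small $\delta$, $\ \int_0^\infty\|R(t)\|_{\rm loc}^2\,dt\lesssim\delta^2$.*

*Proof.* Use Lemma 4 with $x(t)=\rho(t)$, $\sigma=\sigma_0$ and $\phi$ odd. Then $|\phi(y)|\le|y|$, so $m\lesssim1$ independently of $A$. For large $A$ and small $\delta$,
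$$\dot I_1\le-\gamma\|R\|_A^2+C_1[R]^2,$$
with $\gamma,C_1>0$ independent of $A$. Lemma 6 with $\beta=\gamma/(2C_1)$ gives
$$\dot I_1\le-\tfrac\gamma2\|R\|_A^2+C_2\mathcal D,$$
with $C_2$ independent of $A$ and of $h\le h_\beta$.

In Lemma 5 choose first $h$ small, then $A$ large, then $\delta$ small. We obtain
$$\frac d{dt}(I_1+4C_2I_2)\le-\frac\gamma4\|R\|_A^2 .$$
Now $h$ and $A$ are fixed, so $|I_1|+|I_2|\lesssim\delta^2$. Integration in time finishes the proof. ∎

## 4. Proof of Theorem 1

Choose $C_0$ so large that $8\|\varepsilon\|_{L^\infty}^{p-1}\le C_0\delta^{p-1}$, and $\delta_0$ so small that $\sigma_0<1-C_0\delta_0^{p-1}$.

**Part (b).** Lemma 4 applies with $A$ large depending on $\sigma$ and with $\phi$ odd. Then $m\lesssim A$. Integrating it and using Proposition 7 bounds the first integral in (b).

Apply this bound to $x(t)=st$ and integrate over $|s|\le\sigma$. For $t\ge1$ and $|x|\le\sigma t$, the set $\{|s|\le\sigma:|x-st|\le1\}$ has measure at least $\sigma/t$. This bounds the second integral.

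**Decay at all large times.** Let $\chi\in C_c^\infty(-1,1)$ and $s<1$. We claim that
$$\sup_{|x_0|\le\sigma t}\|\chi(\cdot-x_0)\mathbf r(t)\|_{X^s}\to0\qquad(t\to\infty).\tag{13}$$
By (8), $\mathbf r_t$ is bounded in $X^{-1}$. By interpolation, $\mathbf r$ is uniformly continuous in $X^s$.

If (13) fails, there are therefore $t_n\to\infty$, $|x_n|\le\sigma t_n$ and $\tau>0$ such that $\|\mathbf r(t)\|_{X(|x-x_n|\le1)}\ge\tau$ on $[t_n,t_n+\tau]$. Fix $\sigma<\sigma'<1-C_0\delta^{p-1}$. After passing to a subsequence with $t_{n+1}/t_n$ large, there is a $\sigma'$-Lipschitz curve equal to $x_n$ on each $[t_n,t_n+\tau]$. This contradicts (b).

Since $\sup|\dot\rho|<\sigma_0$, (13) shows that $R(t)\to0$ in $X^s_{\rm loc}$, hence weakly in $X$. Thus $[R]\to0$, and $\dot\rho-c\to0$ by (9).

**Convergence of the speed.** The computation (10) with weight $1$ gives $|\frac d{dt}P(R)|\lesssim\|R\|_{\rm loc}^2$. So $P(R(t))$ converges. In the conserved quantity
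$$P(U)=\pi(c)+\langle Q,\eta-c\varepsilon\rangle+P(R),$$
the middle term tends to zero. Hence $\pi(c(t))$ converges.

The limit points of $c(t)$ form an interval on which $\pi$ is constant. By (2), this interval is a single point $c_+$, even at the critical speed. This proves (a). Part (c) follows from (13) with $s>1/2$. ∎

## 5. Scattering: proof of Theorem 2(a)

Let $D=-i\partial_x$, $\langle\xi\rangle=\sqrt{1+\xi^2}$, $\Omega(\xi)=\xi\langle\xi\rangle$ and $B=|D|\langle D\rangle^{-1}$. For $U=(u,v)$ put $u_\pm=\frac12(u\mp\langle D\rangle^{-1}v)$. Then $u=u_++u_-$, and $S(t)$ acts on $u_\pm$ as $e^{\mp it\Omega(D)}$. Also,
$$\tfrac12\|U\|_X^2=\|u_+\|_{H^1}^2+\|u_-\|_{H^1}^2,\qquad P(U)=\|u_-\|_{H^{1/2}}^2-\|u_+\|_{H^{1/2}}^2.\tag{14}$$

We use the norms of Kenig, Ponce and Vega [KPV] in the two frames moving at the speed of sound:
$$\|g\|_{L^{q_1,q_2}_\pm}=\|g(t,x\pm t)\|_{L_x^{q_1}L_t^{q_2}} .$$

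**Lemma 8.** *With the sign $\iota$ independent of the sign in the exponent,*
$$\|Be^{\mp it\Omega(D)}g\|_{L_\iota^{\infty,2}\cap L_\iota^{10,10/3}}\lesssim\|g\|_{L^2}.\tag{15}$$
*With matching signs,*
$$\|e^{\mp it\Omega(D)}g\|_{L_\pm^{5,10}}\lesssim\|g\|_{H^1}.\tag{16}$$

*Proof.* Put $\psi=\Omega-\xi$. Direct computation gives
$$|\psi|\asymp|\xi|^3/\langle\xi\rangle,\qquad\psi'\asymp\xi^2/\langle\xi\rangle,\qquad|\psi''|=|\Omega''|\asymp|\xi|/\langle\xi\rangle .$$
Both phases $\Omega\pm\xi$ are increasing, with derivative $\gtrsim\xi^2/\langle\xi\rangle^2$. Plancherel's theorem in $t$ gives the $L^{\infty,2}_\iota$ bound.

The kernel of $B^2e^{it\Omega(D)}$ is $O(|t|^{-1/2})$. To see this, apply van der Corput's lemma on $|\xi|\ge1$ and on each dyadic interval in $|\xi|\le1$, and sum. The $TT^*$ argument then bounds $Be^{\mp it\Omega(D)}g$ in $L^6_{t,x}$, a norm that is the same in both frames. Interpolation with $L_\iota^{\infty,2}$ gives (15).

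For (16) it suffices to treat $e^{-it\psi(D)}g$ with $\hat g$ supported in $\xi>0$. Let $\hat g_j$ be the restriction of $\hat g$ to $2^j\le\psi<2^{j+1}$. On this interval $\xi\asymp\xi_j$ for some $\xi_j$.

Change variables to $\tau=\psi(\xi)$ and regard $x$ as the evolution variable. The datum has $L^2_t$ norm $\asymp\psi'(\xi_j)^{-1/2}\|g_j\|_{L^2}$. The phase $\psi^{-1}$ has second derivative of size $d_j=\psi''(\xi_j)/\psi'(\xi_j)^3$. Van der Corput's lemma and $TT^*$, for the admissible pair $\frac25+\frac1{10}=\frac12$, give
$$\|e^{-it\psi(D)}g_j\|_{L_x^5L_t^{10}}\lesssim d_j^{-1/5}\psi'(\xi_j)^{-1/2}\|g_j\|_{L^2}\asymp\langle\xi_j\rangle^{1/10}\|g_j\|_{L^2}.$$
The Littlewood–Paley inequality in $t$ and Minkowski's inequality let us sum in $\ell^2_j$. ∎

For a time interval $\Delta$ put
$$\mathcal N(\Delta)=\sum_\pm\Big(\|1_\Delta r_\pm\|_{L_\pm^{5,10}}+\|1_\Delta\partial_xr_1\|_{L_\pm^{10,10/3}}\Big).$$
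Let $W(t)=S(-t)\mathbf r(t)$, and let
$$M(T)=\sup_{[0,T]}\|W\|_X+\sup\Big(\sum_j\|W(t_{j+1})-W(t_j)\|_X^2\Big)^{1/2},$$
where the last supremum is over partitions of $[0,T]$. By (8), $W$ is $C^1$ in $X$. So $M$ is finite and continuous, and $M(0)\lesssim\delta$.

**Step 1: $\mathcal N([0,T])\lesssim M(T)$.** We use the argument of Koch and Tataru [KT]. All exponents in $\mathcal N$ exceed $3$, so the cube of each of its norms is subadditive over disjoint time intervals. Consider a step function with $n$ steps and values of $X$-norm at most $\lambda$. By Lemma 8, putting it in place of $W$ gives $\mathcal N\lesssim n^{1/3}\lambda$.

Define step functions $W_l$ by freezing $W$ until it has moved by $2^{-l}M(T)$, and then restarting. Each has at most $4^l+1$ steps, and $W_l\to W$ uniformly. The function $W_0$ contributes $O(M(T))$, and $W_{l+1}-W_l$ contributes $O(4^{l/3}2^{-l}M(T))$. The sum converges.

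**Step 2: increments of $W$.** Let $\tilde U=(\tilde u,\tilde v)$ be a free solution of $X$-norm one, and let $\Delta=[t_1,t_2]$. By (8),
$$\big(W(t_2)-W(t_1),\tilde U(0)\big)_X=\int_\Delta\big(\mathbf g,\tilde U(\cdot+\rho)\big)_X\,dt-\int_\Delta\!\int f(r_1)_x\,\tilde v\,dx\,dt .$$
Identity (10) for free solutions, along $x(t)=\rho(t)$, gives $\int_0^\infty\|\tilde U(t,\cdot+\rho)\|_{\rm loc}^2\,dt\lesssim1$. Since $f'$ is now locally Lipschitz, $|G'|\lesssim Q(|\varepsilon|+|\varepsilon'|)$. With (9), the first term is therefore $O\big((\int_\Delta\|R\|_{\rm loc}^2)^{1/2}\big)$.

Writing $\tilde v=\langle D\rangle^{-2}\tilde v+B^2\tilde v$, the second term becomes
$$\iint f(r_1)\,\partial_x\langle D\rangle^{-2}\tilde v-\iint f'(r_1)\,\partial_xr_1\,B^2\tilde v .$$
Both $\partial_x\langle D\rangle^{-2}\tilde v$ and $B^2\tilde v$ satisfy (15). Since $p\ge5$ and $|r_1|\le1$,
$$|f(r_1)|\lesssim|r_+|^5+|r_-|^5,\qquad|f'(r_1)|\lesssim|r_+|^4+|r_-|^4 .$$
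Apply Hölder's inequality in the frame of each $r_\pm$. The first integral uses $L^{1,2}\times L^{\infty,2}$, and the second uses $L^{5/4,5/2}\times L^{10,10/3}\times L^{10,10/3}$. Hence
$$\|W(t_2)-W(t_1)\|_X^2\lesssim\int_\Delta\|R\|_{\rm loc}^2\,dt+\mathcal N(\Delta)^{10}.$$

**Step 3: conclusion.** All exponents in $\mathcal N$ are at most $10$. Minkowski's inequality therefore gives $\sum_j\mathcal N(\Delta_j)^{10}\lesssim\mathcal N([0,T])^{10}$ for every partition of $[0,T]$. By Proposition 7 and Steps 1 and 2,
$$M(T)\lesssim\delta+M(T)^5 .$$
By continuity, $M(T)\lesssim\delta$ for all $T$. So $W$ has bounded $2$-variation and has a limit $U_\infty$ in $X$. This proves (3).

Finally, $\Omega'(\xi)>1$ for $\xi\ne0$. By density and nonstationary phase, the $+$ part of a free solution tends to zero in $X(x\le t)$, and the $-$ part tends to zero in $X(x\ge-t)$. This gives the last assertion. ∎

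## 6. The centre-stable manifold: proof of Theorem 3

Here $c=c_0$ is fixed, and $\pi'(c)<0$. Put
$$J=\begin{pmatrix}0&\partial_y\\\partial_y&0\end{pmatrix},\qquad\mathcal L=\begin{pmatrix}L+c^2&c\\c&1\end{pmatrix},\qquad\mathcal A_c=J\mathcal L,\qquad\Pi=(-cQ,Q).$$
Then $\mathcal L\mathbf Q'=0$, $\mathcal L\partial_c\mathbf Q=-\Pi$ and $J\Pi=\mathbf Q'$. The form
$$\mathcal H(R)=\langle\mathcal LR,R\rangle=\langle L\varepsilon,\varepsilon\rangle+\|\eta+c\varepsilon\|_{L^2}^2$$
is a compact perturbation of a coercive form on $X$. By Sturm's theorem it has Morse index one and kernel $\mathbb R\mathbf Q'$.

On each $X^s$, $\mathcal A_c$ is a bounded perturbation of $\mathcal A+c\partial_y$. It therefore generates a group and has domain $X^{s+2}$. On $X$ this group preserves $\mathcal H$ and $\langle\Pi,\cdot\rangle$.

### Step 1: the hyperbolic modes

Linear instability is known [SS]. We include a short proof by Krein's fixed-point argument.

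The invariant space $Z=\{R\in X:\langle\Pi,R\rangle=0\}$ is the $\mathcal H$-orthogonal complement of $\partial_c\mathbf Q$, and $\mathcal H(\partial_c\mathbf Q)=-\pi'(c)>0$. Hence
$$Z/\mathbb R\mathbf Q'\cong\mathbb R\oplus Z_0,\qquad\mathcal H(s,\zeta)=-s^2+|\zeta|^2,$$
where $(Z_0,|\cdot|)$ is a Hilbert space.

The group preserves the convex cone $\{s\ge|\zeta|,\ s>0\}$. So does the resolvent $\int_0^\infty e^{-\lambda t}e^{t\mathcal A_c}dt$ for large $\lambda$. After normalizing $s=1$, the resolvent induces a weakly continuous self-map of the closed unit ball of $Z_0$. By the Schauder–Tychonoff theorem this map has a fixed point. Thus there are $Y\in Z\setminus\mathbb R\mathbf Q'$ and real $\nu,k$ with
$$\mathcal A_cY=\nu Y+k\mathbf Q' .$$
If $\nu=0$, then $\mathcal L(Y+k\partial_c\mathbf Q)=0$. Since $\partial_c\mathbf Q\notin Z$, this forces $k=0$ and $Y\in\mathbb R\mathbf Q'$, a contradiction. So $\nu\ne0$, and $Y+k\nu^{-1}\mathbf Q'$ is an eigenfunction.

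The reflection $y\mapsto-y$ anticommutes with $\mathcal A_c$. We therefore obtain $\nu>0$ and $Y_\pm\in\bigcap_sX^s$ with $\mathcal A_cY_\pm=\pm\nu Y_\pm$. Normalize $\|Y_+\|_{X^0}=1$.

Conservation of $\mathcal H$ gives $\mathcal H(Y_\pm)=0$. Also $\langle\mathcal LY_+,Y_-\rangle\ne0$, because a form of index one cannot vanish on a plane that meets its kernel trivially. Define
$$\ell_\pm(R)=\frac{\langle\mathcal LY_\mp,R\rangle}{\langle\mathcal LY_+,Y_-\rangle},\qquad X_{cs}=X\cap\ker\ell_+ .$$
Then $\ell_\pm\mathcal A_c=\pm\nu\ell_\pm$, $\ell_\pm(Y_\pm)=1$ and $\ell_\pm(Y_\mp)=\ell_\pm(\mathbf Q')=0$.

The plane spanned by $Y_\pm$ contains a negative direction. Hence $\mathcal H\ge0$ on its $\mathcal H$-orthogonal complement $\ker\ell_+\cap\ker\ell_-$, and vanishes there only on $\mathbb R\mathbf Q'$. By compactness,
$$\|R\|_X^2\le C\mathcal H(R)+C'\big(\ell_+(R)^2+\ell_-(R)^2\big)\quad\text{if }\langle\varepsilon,Q'\rangle=0.\tag{17}$$

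For $R\in\ker\ell_+\cap\ker\ell_-$, write $e^{t\mathcal A_c}R=R^\perp(t)+k(t)\mathbf Q'$, with the first component of $R^\perp$ orthogonal to $Q'$. Then (17) gives $\|R^\perp\|_X\lesssim\|R\|_X$. Pairing the first component of the equation with $Q'$ gives $|\dot k|\lesssim\|R\|_X$. Therefore, for all $R\in X$, $t\ge0$ and $s=1$,
$$\|e^{t\mathcal A_c}R-e^{\nu t}\ell_+(R)Y_+\|_{X^s}\lesssim(1+t)\|R\|_{X^s}.\tag{18}$$
The operator on the left commutes with the isomorphism $\lambda-\mathcal A_c:X^1\to X^{-1}$. So (18) holds for $s=-1$, and by interpolation for $s=0$.

### Step 2: existence

For $R_0=0$ take $\Gamma=0$. Otherwise let $R_0\in X_{cs}$ have small norm $\varrho$, and let $U(0)=\mathbf Q+R_0+bY_+$ with $|b|\le\varrho/2$.

While $U$ is near the orbit of $\mathbf Q$, modulate the position only:
$$U(t,\cdot+\rho)=\mathbf Q+R,\qquad\langle\varepsilon,Q'\rangle=0 .$$
Then $|\dot\rho-c|\lesssim\|R\|_X$ and $R_t=\mathcal A_cR+(\dot\rho-c)(\mathbf Q+R)'-(0,N')$. Since $\ell_\pm(\mathbf Q')=0$, the coordinates $b_\pm=\ell_\pm(R)$ satisfy
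$$\dot b_\pm=\pm\nu b_\pm+O(\|R\|_X^{1+\alpha}),\qquad b_+(0)=b+O(\varrho^2).$$
Also $\|R(0)\|_X\lesssim\varrho$.

The conserved quantity $(E+cP)(U)-(E+cP)(\mathbf Q)$ equals $\frac12\mathcal H(R)+O(\|R\|_X^{2+\alpha})$. By (17),
$$\|R\|_X\lesssim\varrho+|b_+|+|b_-| .$$
As long as $|b_+|<\varrho$, the equation for $b_-$ then gives $\sup\|R\|_X\lesssim\varrho+\sup\|R\|_X^{1+\alpha}$. By continuity, the solution exists and satisfies $\|R\|_X\le C\varrho$ up to the first time $T_*(b)\le\infty$ at which $|b_+|=\varrho$.

Put $\lambda=C_3\varrho^{1+\alpha}$, with $C_3$ so large that $|\dot b_+-\nu b_+|\le\nu\lambda/2$ on $[0,T_*)$ and $|b_+(0)-b|\le\lambda/2$. For small $\varrho$ we have $4\lambda<\varrho$. Consider
$$\mathcal O_\pm=\{b\in[-2\lambda,2\lambda]:\ \pm b_+(t)>\lambda\text{ for some }t<T_*(b)\}.$$
These sets are relatively open by continuous dependence, and $\pm2\lambda\in\mathcal O_\pm$. They are disjoint, because $|b_+|$ increases once it exceeds $\lambda$.

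By connectedness, some $b=:\Gamma(R_0)$ lies in neither. For this $b$ we have $T_*=\infty$. The solution is $C\varrho$-trapped, and $|\Gamma(R_0)|\le2\lambda$.

### Step 3: uniqueness and the Lipschitz bound

We use an invariant cone, as in [BJ]. We work in $X^0$, where the flow is Lipschitz on $X$-bounded sets of solutions even for $p<2$. Indeed, $\|(f(u)-f(\tilde u))_x\|_{H^{-1}}\lesssim\|u-\tilde u\|_{L^2}$.

Let $U,\tilde U$ be $\delta$-trapped, with data within $\delta$ of $\mathbf Q$. Fix a large $T$. Choose $a_n$ with $a_0=0$ and $\|U(nT,\cdot+a_n)-\mathbf Q\|_X\le2\delta$. Put
$$D_n=(U-\tilde U)(nT,\cdot+a_n),\qquad\mathcal C=\{R:\|R\|_{X^0}\le2|\ell_+(R)|\}.$$
We show that $D_0\notin\mathcal C\setminus\{0\}$.

First, there is $s_0>0$, independent of $T$ and $\delta$, such that
$$D_n\in\mathcal C\ \text{ and }\ \|D_n\|_{X^0}\le s_0\quad\Longrightarrow\quad\|D_n\|_{X^0}\lesssim\delta.\tag{19}$$
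Indeed, $D_n=\mathbf Q-\mathbf Q(\cdot-s)+O_X(\delta)$ for some $s$, and smallness gives $|s|\lesssim\|D_n\|_{X^0}+\delta$. Since $\ell_+(\mathbf Q')=0$, we have $|\ell_+(D_n)|\lesssim s^2+\delta$. So $\|D_n\|_{X^0}\lesssim\|D_n\|_{X^0}^2+\delta$, which proves (19).

Assume the hypotheses of (19). Below, $o(1)$ refers to $\delta\to0$ with $T$ fixed, uniformly in $n$. For $0\le t\le T$, evaluate both solutions at $(nT+t,\cdot+a_n+ct)$. By Gronwall's inequality they are within $C_T\delta$ of $\mathbf Q$ in $X^0$. Hence $a_{n+1}-a_n-cT=o(1)$. By interpolation with the $H^1$ bound, their first components are $Q+o(1)$ in $L^\infty$.

Their difference $\mathbf d=(d_1,d_2)$ therefore solves
$$\mathbf d_t=\mathcal A_c\mathbf d-\big(0,(\tilde Vd_1)'\big),\qquad\|\tilde V\|_{L^\infty}=o(1).$$
Duhamel's formula and (18) in $X^0$ give
$$D_{n+1}=e^{\nu T}\ell_+(D_n)\,(Y_++e_n),\qquad\|e_n\|_{X^0}\le C(1+T)e^{-\nu T}+o(1).$$
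Choose $T$ large and then $\delta$ small. It follows that $D_{n+1}\in\mathcal C$, $\|D_{n+1}\|_{X^0}\le C_T\delta\le s_0$, and $|\ell_+(D_{n+1})|\ge2|\ell_+(D_n)|$. If $D_0\in\mathcal C\setminus\{0\}$, induction makes $D_n$ unbounded, which is impossible.

Now let the data be $\mathbf Q+R_0+bY_+$ and $\mathbf Q+\tilde R_0+\tilde bY_+$, with $R_0,\tilde R_0\in X_{cs}$. We have shown that $2|b-\tilde b|\le\|D_0\|_{X^0}$. By the triangle inequality,
$$|b-\tilde b|\le\|R_0-\tilde R_0\|_{X^0}.$$
Together with Step 2, this proves Theorem 3 for $\varrho_0$ small compared with $\delta$. ∎

## 7. Failure of scattering: proof of Theorem 2(b)

Let $p<5$. By moving $c_0$ slightly and decreasing $\delta$, we may assume that $\pi'\ne0$ on $|c-c_0|\le C_0\delta$.

As $c\to1$ we have $\|\mathbf Q_c\|_X\to0$. Since $\frac d{dc}E(\mathbf Q_c)=-c\pi'(c)$, near $c=1$ we also have
$$\frac d{dc}(E+P)(\mathbf Q_c)=(1-c)\pi'(c)>0 .$$
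We can therefore fix $c_1$ such that $\|\mathbf Q_{c_1}\|_X$ is as small as we wish and
$$(E+P)(\mathbf Q_{c_1})<0.\tag{20}$$

**Construction.** There are $\delta$-trapped solutions $U_n$ with
$$U_n(0)=\mathbf Q_{c_0}+\mathbf Q_{c_1}(\cdot-n)+o_X(1)\qquad(n\to\infty).$$
If $\pi'(c_0)>0$, this follows from orbital stability.

If $\pi'(c_0)<0$, let $R_n$ be the projection of $\mathbf Q_{c_1}(\cdot-n)$ onto $X_{cs}$ along $Y_+$, and take $U_n(0)=\mathbf Q_{c_0}+R_n+\Gamma(R_n)Y_+$. We must check that $\Gamma(R_n)\to0$. Let $b$ be a limit point of this sequence. The $U_n$ are bounded in $X$ and equi-Lipschitz in $X^{-1}$. Along a subsequence they converge weakly in $X$ at each time, with first components converging locally uniformly.

The limit satisfies Duhamel's formula, so it is the solution with datum $\mathbf Q_{c_0}+bY_+$. It is $\delta$-trapped by weak lower semicontinuity, since the centres $\rho_n(t)$ are bounded for each $t$. Theorem 3 gives $b=\Gamma(0)=0$.

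**Contradiction.** Suppose that every $U_n$ satisfies (3). Let $k_\pm$ be the $\pm$ components of its scattering state; we suppress their dependence on $n$.

Apply Lemma 4 with $x(t)=n/2+\sigma_0t$ and $\phi(-\infty)=0$. Then $\sup_tm(t)\to0$ as $n\to\infty$, so Proposition 7 gives $I_1(t)\le I_1(0)+o(1)$ uniformly in $t$. We have $I_1(0)/\phi(+\infty)=P(\mathbf Q_{c_1})+o(1)$. By (14) and the last paragraph of Section 5, $I_1(t)/\phi(+\infty)\to-\|k_+\|_{H^{1/2}}^2$ as $t\to\infty$. Thus
$$\|k_+\|_{H^{1/2}}^2\ge-P(\mathbf Q_{c_1})-o(1).\tag{21}$$

Since $\pi'$ has constant sign, there is $s$ between $c_0$ and $c_+$ such that
$$(E+sP)(\mathbf Q_{c_+})-(E+sP)(\mathbf Q_{c_0})=\int_{c_0}^{c_+}(s-c)\pi'(c)\,dc=0 .$$
A free solution tends weakly to zero in the soliton frame, and its first component tends to zero in $L^\infty$. So conservation of $E+sP$, together with (3), (14) and (21), gives
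$$(E+sP)(\mathbf Q_{c_1})+o(1)=\sum_\pm\big(\|k_\pm\|_{H^1}^2\mp s\|k_\pm\|_{H^{1/2}}^2\big)\ge-(1-s)P(\mathbf Q_{c_1})-o(1).$$
Hence $(E+P)(\mathbf Q_{c_1})\ge-o(1)$. For large $n$ this contradicts (20). ∎
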